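\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Remark}{Remark}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}

\title{The Capacity of Byzantine Broadcast Under Arbitrary Collusion Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the zero-error capacity of Byzantine broadcast for arbitrary link capacities and an arbitrary pattern of colluding faulty nodes, under the usual conditions that allow every node to broadcast one bit. It is the smallest capacity of a cut in an explicit family. For threshold patterns, this shows that an upper bound of Liang and Vaidya is tight, where one third of it was previously guaranteed. The main tool is a nonlinear code that tests equality at the minimum-cut rate on all graphs at once. This code also shows that the cost of testing equality in any network is the value of a linear program, and it gives the exponent of perfect hash families for all parameters.
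\end{abstract}

\section{Introduction}
Byzantine broadcast goes back to Pease, Shostak and Lamport \cite{PSL}. A source has a message, some nodes are faulty, and the honest nodes must output a common value, which must be the message if the source is honest. With $N$ nodes of which any $T$ may be faulty, this is possible when $N\ge 3T+1$ and the network is $(2T+1)$-connected \cite{PSL,Dolev}. Liang and Vaidya \cite{LV11} asked for the \emph{capacity}: the largest rate at which a long message can be broadcast without error over links of given capacities. The results that we are aware of are
1) the capacity of four-node networks and of complete networks with equal links \cite{LV11};
2) a protocol for the complete network that sends $N(N-1)/(N-T)$ bits per message bit \cite{LV10};
3) for general networks, the bounds \cite{LV12}
\begin{align}
\frac{\gamma^*\rho^*}{\gamma^*+\rho^*}\le C\le\min\{\gamma^*,2\rho^*\}. \label{old}
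\end{align}
Here $\gamma^*$ is the smallest directed cut that the faulty nodes can leave between the source and a receiver, and $2\rho^*$ is the smallest undirected cut of a subnetwork on $N-T$ nodes.

The two sides of (\ref{old}) can differ by a factor of three, for two reasons. The protocol of \cite{LV12} first delivers the message and then tests that the copies are equal, so the two tasks share the time. Also, its test is linear and runs at only half the rate of the cut.

Testing equality is a difficult problem even when no node is faulty \cite{LVeq}. Alon, Efremenko and Sudakov \cite{AES} bounded its total cost from below by a fractional packing of cuts. They matched this bound for Hamiltonian graphs and some other classes, and left the general graph open. With faults there is a further difficulty: one test must work inside the honest subnetwork, whichever subnetwork that is.

Yao, Liu and Kang \cite{YLK} overcame a similar difficulty in private information retrieval. To handle an arbitrary collusion pattern, they take a single MDS code that serves all colluding sets, and spread its symbols over the databases in proportion to a solution of a linear program. They then weight one inequality per colluding set by a solution of the dual program, and the two bounds meet.

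We carry this method over to networks. For every collusion pattern $\cP$, the capacity of Byzantine broadcast turns out to be
\begin{align}
C_\cP=\min_{\cK}\sum_{e\in\cK}c_e, \nonumber
\end{align}
where $c_e$ is the capacity of link $e$ and $\cK$ ranges over the cuts defined in Section~\ref{model}. In particular, the upper bound in (\ref{old}) is tight. We also show that the cost of testing equality is the value of a linear program, for every network and pattern.

The MDS property is too weak for these problems, and most of our work lies in replacing it. The ingredients are
1) a construction of Vrana and Christandl \cite{VC}, which, combined with the method of Behrend \cite{Behrend}, gives an optimal equality test for one known graph;
2) the Chinese remainder theorem, by which we merge the tests for all graphs into one code;
3) a superposition of the test for one block on the delivery of the next, so that testing takes almost no extra time.

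\section{System Model}\label{model}
The network has nodes $[1:N]$, $N\ge2$, and a set $\mathcal{E}$ of directed links. It is synchronous, and link $e$ carries $c_e$ bits per round, where $c_e$ is a positive integer. Silence is read as zeros. The \emph{collusion pattern} $\cP$ is a nonempty family of subsets of $[1:N]$ that is closed under taking subsets. The nodes of an unknown set $\cT\in\cP$ are faulty. They know all inputs and may send anything. The other nodes are honest and follow a deterministic protocol.

\emph{Broadcast.} Node $1$ is the source and holds $W\in\{0,1\}^L$. After a fixed number of rounds, all honest nodes must output the same string, and this string must be $W$ if the source is honest. If $R(L)$ is the least number of rounds that suffices, the capacity is $C_\cP=\limsup_{L\to\infty}L/R(L)$. For this problem we assume that
\begin{itemize}
\item[(A1)] no two sets in $\cP$ cover $[1:N]$;
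\item[(A2)] for every node, some protocol broadcasts one bit with that node as the source.
\end{itemize}
Both hold in the setting of \cite{LV12}, where $\cP$ consists of all sets of size at most $T$, $N\ge3T+1$, and the connectivity is at least $2T+1$.

\emph{Equality testing.} Every node holds a string in $\{0,1\}^L$ and ends by accepting or rejecting. If no node is faulty and the strings are equal, all nodes must accept. If all honest nodes accept, their strings must be equal. Here the $c_e$ play no role. The protocol fixes in advance how many bits each link carries in each round, and $D_\cP(L)$ is the least possible total. We assume that deleting any $\cT\in\cP$ leaves the network connected when directions are ignored. The case $\cP=\{\emptyset\}$ is the problem of \cite{AES}, up to the $O(N)$ bits needed to announce the verdict.

Two kinds of cuts will appear. Let $\cT\in\cP$, and split $[1:N]\setminus\cT$ into nonempty sets $\cS$ and $\cS'$. The links between $\cS$ and $\cS'$, in both directions, form an \emph{agreement cut} of $\cT$.

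A \emph{record} $\cD$ is a collection of sets of one or two nodes, such that some $\cT\in\cP$ intersects all of them. We say that such a $\cT$ \emph{explains} $\cD$. A node is \emph{live} if some explaining set omits it. A link is live if its ends are live and do not form a member of $\cD$. Note that if $\cT$ explains $\cD$, then all nodes outside $\cT$, and all links between them, are live. Suppose that the source is live, and split the live nodes into $\cS\ni1$ and $\cS'\ne\emptyset$. The live links from $\cS$ to $\cS'$ form a \emph{delivery cut} of $\cD$.

Let $M$ be the number of agreement cuts, over all $\cT\in\cP$, and let $\mathbf{B}_\cP$ be the $|\mathcal{E}|\times M$ incidence matrix of links and agreement cuts. We write $\mathbf{1}$ and $\mathbf{0}$ for the all-one and all-zero vectors.

\section{Main Results}
\begin{Theo}\label{thmB}
Under (A1) and (A2), the capacity of Byzantine broadcast is
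\begin{align}
C_\cP=\min_{\cK}\sum_{e\in\cK}c_e, \label{cap}
\end{align}
where $\cK$ ranges over all agreement cuts and all delivery cuts.
\end{Theo}

\begin{Theo}\label{thmE}
The cost of equality testing satisfies $\lim_{L\to\infty}D_\cP(L)/L=S^*$, where $S^*$ is the value of
\begin{align}
\text{(LP1)}\qquad \min_{\mathbf{y}}\ \mathbf{1}^T\mathbf{y}\quad\text{subject to}\quad \mathbf{B}_\cP^T\mathbf{y}\ge\mathbf{1},\quad \mathbf{y}\ge\mathbf{0}. \nonumber
\end{align}
\end{Theo}

Both theorems rest on the following code. A \emph{test graph} is a loopless multigraph, with at least two vertices, whose edges are distinct elements of $[1:n]$. It is $k$-edge-connected if every cut has at least $k$ edges.

\begin{Theo}\label{thmC}
Let $n\ge k\ge1$ and $\eta>0$. For every sufficiently large $q$, there is a code $\cC\subseteq[1:q]^n$ with $|\cC|\ge q^{k-\eta}$ and the following property. Place a codeword on each vertex of any $k$-edge-connected test graph. If, for every edge $e$, the codewords at the ends of $e$ agree in coordinate $e$, then all these codewords are the same.
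\end{Theo}

Theorem~\ref{thmC} has a consequence outside networks. A code in $[1:q]^n$ is a \emph{$t$-perfect hash family} if any $t$ distinct codewords are pairwise different in some coordinate. Let $p_t(n,q)$ be the largest size of such a code.

\begin{Cor}\label{corH}
For fixed $n\ge1$ and $t\ge2$, we have $p_t(n,q)=q^{\lceil n/(t-1)\rceil-o(1)}$ as $q\to\infty$.
\end{Cor}

\begin{Remark}\normalfont
For threshold patterns, the smallest delivery cut is $\gamma^*$ and the smallest agreement cut is $2\rho^*$. Thus the converse of Theorem~\ref{thmB} is that of \cite{LV12}, extended to general patterns. The new part is achievability.
\end{Remark}

\begin{Remark}\normalfont
For two vertices, the property in Theorem~\ref{thmC} says that distinct codewords agree in fewer than $k$ coordinates. Hence $|\cC|\le q^k$, and the exponent is optimal. For a single test graph, the theorem is implicit in \cite{VC}, where it takes the form of a statement about tensors. That case suffices for Theorem~\ref{thmE} with $\cP=\{\emptyset\}$, although we have not seen this pointed out. The other results need one code for many graphs.
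\end{Remark}

\begin{Remark}\normalfont
Blackburn, Etzion, Stinson and Zaverucha \cite{BESZ} proved the upper bound $O(q^{\lceil n/(t-1)\rceil})$ for separating hash families of total weight $t$, which include $t$-perfect hash families. They asked whether the exponent is attained when $t-1$ does not divide $n$. Wei, Zhang and Ge \cite{WZG} showed that it is for $n=t$, where the exponent is $2$. Corollary~\ref{corH} answers the question in all cases.
\end{Remark}

\section{Proofs}
\subsection{Achievability}
Theorem~\ref{thmC} is proved in Appendix~\ref{appC}. The main idea is as follows. For each test graph, there are integer linear forms that make a good test on a large set of inputs. Different graphs need different forms, but each graph needs its forms only modulo a prime power that we are free to choose. We can therefore choose one set of forms that has the right residues for every graph.

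We now spread the coordinates of this code over the links.

\emph{Equality testing.} Let $\mathbf{y}$ be a rational feasible solution of (LP1), and let $k$ be a positive integer with $k\mathbf{y}$ integral. Replace each link $e$ by $ky_e$ parallel \emph{unit links}, and index the $n=k\mathbf{1}^T\mathbf{y}$ unit links by $[1:n]$. Fix $\eta\in(0,1)$, let $\tau=\lceil L/(k-\eta)\rceil$, and take the code of Theorem~\ref{thmC} with $q=2^\tau$. All nodes use the same injective map from $\{0,1\}^L$ to $\cC$. On unit link $e$, the sender transmits coordinate $e$ of its codeword. The receiver rejects if this differs from coordinate $e$ of its own codeword.

Equal strings are accepted when there are no faults. Suppose that $\cT$ is faulty and that there are at least two honest nodes. Since $\mathbf{B}_\cP^T\mathbf{y}\ge\mathbf{1}$, the unit links among the honest nodes form a $k$-edge-connected test graph. If these nodes all accept, their codewords are therefore equal. The cost is $n\tau$, so letting $L\to\infty$ and then $\eta\to0$ gives
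\begin{align}
\limsup_{L\to\infty}D_\cP(L)/L\le\mathbf{1}^T\mathbf{y}. \label{achE}
\end{align}

\emph{Broadcast.} We first give a procedure that either delivers a batch of data or raises an alarm. In it, a unit link carries at most one bit per round.

\begin{Lem}\label{batch}
Let $\cD$ be a record whose source is live, and let $k\ge1$. Suppose that the live links are split into unit links so that every delivery cut of $\cD$, and every agreement cut of every set explaining $\cD$, contains at least $k$ unit links. Let $\eta\in(0,1)$ and $J\ge1$, let $\tau$ be sufficiently large, and put $\ell=\lfloor(k-\eta)\tau\rfloor$.

There is a procedure for the live nodes that lasts $(J+1)(\tau+N)$ rounds and sends $(J+1)\tau$ bits on each unit link. The source has an input of $J\ell$ bits, which is also its estimate. Every live node ends with an estimate and may raise an alarm. Moreover,
\begin{itemize}
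\item[(a)] if all live nodes follow the procedure, no alarm is raised;
\item[(b)] if the faulty set explains $\cD$ and no honest node raises an alarm, all honest nodes have the same estimate.
\end{itemize}
\end{Lem}
\begin{IEEEproof}
We may assume that there are at least two live nodes. Edmonds' theorem \cite{Edmonds} states that a directed multigraph has $k$ edge-disjoint spanning arborescences rooted at a vertex if at least $k$ edges leave every proper vertex subset containing the root. By the hypothesis on delivery cuts, the unit links contain $k$ such trees, rooted at the source and spanning the live nodes.

Take the code of Theorem~\ref{thmC} with $q=2^\tau$ and one coordinate per unit link, and fix an injective map from $\{0,1\}^\ell$ to $\cC$. For $w\in\{0,1\}^{k\tau}$, let $\phi_e(w)\in\{0,1\}^\tau$ be coordinate $e$ of the codeword of the first $\ell$ bits of $w$. Write $w[1],\dots,w[k]$ for the consecutive $\tau$-bit pieces of $w$.

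The source cuts its input into $J$ blocks of $\ell$ bits and pads them with zeros to obtain $w_1,\dots,w_J\in\{0,1\}^{k\tau}$. It sets $w_0=w_{J+1}=0$. Node $v$ will hold a copy $w_j^v$ of $w_j$, where $w_0^v=0$ and the copies of the source are the true values. There are $J+1$ phases. In phase $j$, each unit link $e$ from $u$ to $v$ is used as follows.
\begin{itemize}
\item If $e$ belongs to tree $i$, then $u$ sends $w_j^u[i]\oplus\phi_e(w_{j-1}^u)$. Node $v$ adds $\phi_e(w_{j-1}^v)$ and calls the result $w_j^v[i]$.
\item If $e$ belongs to no tree, then $u$ sends $\phi_e(w_{j-1}^u)$. Node $v$ raises an alarm if this differs from $\phi_e(w_{j-1}^v)$.
\end{itemize}
A tree link whose tail has depth $d$ is used in rounds $d+1,\dots,d+\tau$ of the phase. Both masks are known when the phase starts, so each bit can be forwarded one round after it arrives, and $\tau+N$ rounds suffice. A node $v$ also raises an alarm if some $w_j^v$ has nonzero padding, or if $w_{J+1}^v\ne0$. Its estimate is $w_1^v,\dots,w_J^v$ without the padding.

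If all live nodes follow the procedure, induction on $j$ shows that all copies are correct. This proves (a).

For (b), we may assume that there are at least two honest nodes. We show by \emph{downward} induction on $j$ that they all hold the same $w_j^v$. For $j=J+1$, all their copies are zero. Suppose that the claim holds for some $j\ge2$, and let $e$ be a unit link from $u$ to $v$, both honest. If $e$ belongs to tree $i$, then
\begin{align}
\phi_e(w_{j-1}^u)\oplus\phi_e(w_{j-1}^v)=w_j^u[i]\oplus w_j^v[i]=0. \nonumber
\end{align}
If $e$ belongs to no tree, then $\phi_e(w_{j-1}^u)=\phi_e(w_{j-1}^v)$ because $v$ raised no alarm. The unit links among the honest nodes form a $k$-edge-connected test graph. By Theorem~\ref{thmC}, the honest copies of $w_{j-1}$ agree in their first $\ell$ bits. Their padding is zero, so they are equal.
\end{IEEEproof}

Alarms are handled by dispute control \cite{BH}, as in \cite{LV12}. Let $k$ be the right-hand side of (\ref{cap}), which we may assume positive, and split each link $e$ into $c_e$ unit links. The hypothesis of Lemma~\ref{batch} then holds for every record with a live source.

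The message is sent in batches of $J\ell$ bits. The honest nodes keep a common record $\cD$, initially empty, that is always explained by the faulty set. If the source is not live, then it is faulty, and they output zeros for the remaining batches. Otherwise, the live nodes run Lemma~\ref{batch} and use (A2) to broadcast whether they raised an alarm. If none did, the estimates are output, and they are correct by (b).

If there is an alarm, every live node uses (A2) to broadcast a report of all bits that it sent and received in the procedure. The source also broadcasts its input, which becomes the output for this batch. The record is then enlarged by two rules:
\begin{itemize}
\item add $\{u,v\}$ if $u$ and $v$ report different contents for a live link between them;
\item add $\{v\}$ if the reported transmissions or the alarm of $v$ differ from what the procedure prescribes, given its reported receptions and input.
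\end{itemize}
Honest nodes report truthfully, so every added set contains a faulty node. Every added set is new, because the link or node in question was live. At least one set is added. Otherwise, by induction on the rounds, the reports would describe a run in which all live nodes follow the procedure and an alarm is raised, contrary to (a).

Hence at most $N^2$ batches end in an alarm, and their total cost does not grow with $L$. Let $R_0$ be the number of rounds needed to broadcast the alarm bits, which does not depend on $J$ or $\tau$. Then
\begin{align}
C_\cP\ge\frac{J\ell}{(J+1)(\tau+N)+R_0}. \nonumber
\end{align}
Letting $\tau\to\infty$, $J\to\infty$ and $\eta\to0$, we obtain $C_\cP\ge k$.

\subsection{Converse}
The following cut arguments are those of \cite{LV12,AES}, written for a general pattern.

\begin{Lem}\label{agree}
In every protocol for broadcast or equality testing, each agreement cut carries at least $L$ bits.
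\end{Lem}
\begin{IEEEproof}
Let the cut be defined by $\cT,\cS,\cS'$. For each $w\in\{0,1\}^L$, consider the fault-free run in which the source holds $w$ (for broadcast) or every node holds $w$ (for equality testing). If the cut carries fewer than $L$ bits, two strings $w\ne w'$ produce the same bits on it.

Give the nodes of $\cS$ their inputs from the run with $w$, and the nodes of $\cS'$ their inputs from the run with $w'$. Let $\cT$ be faulty, and let it send to $\cS$ as in the first run and to $\cS'$ as in the second. By induction on the rounds, $\cS$ sees the first run and $\cS'$ sees the second. In broadcast, they output different strings. In equality testing, they all accept although their strings differ. Both outcomes are forbidden.
\end{IEEEproof}

\begin{Lem}\label{deliver}
Under (A1), in every broadcast protocol each delivery cut carries at least $L$ bits.
\end{Lem}
\begin{IEEEproof}
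Let the cut be defined by $\cD,\cS,\cS'$. Consider the virtual run in which the live nodes follow the protocol, the source holds $w$, and every bit arriving on a link that is not live is replaced by zero.

Let $\cT$ be any set that explains $\cD$. Every link that is not live has an end in $\cT$. So the nodes of $\cT$ can make all other nodes behave as in the virtual run: they send zeros on such links, treat what they receive on them as zeros, and otherwise follow the protocol.

Let $v$ be live. There are explaining sets $\cT_1\not\ni1$ and $\cT_2\not\ni v$, and by (A1) a node $u$ outside both. Taking $\cT_1$ to be faulty shows that $u$ outputs $w$ in the virtual run. Taking $\cT_2$ to be faulty shows that $v$ has the same output as $u$. Thus the nodes of $\cS'$ output $w$. Their outputs are determined by the bits on the cut, so these bits take $2^L$ different values.
\end{IEEEproof}

Now consider the program
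\begin{align}
\text{(LP2)}\qquad \max_{\mathbf{x}}\ \mathbf{1}^T\mathbf{x}\quad\text{subject to}\quad \mathbf{B}_\cP\mathbf{x}\le\mathbf{1},\quad \mathbf{x}\ge\mathbf{0}. \nonumber
\end{align}
Let $\mathbf{d}$ list the numbers of bits that an equality test sends on the links. Lemma~\ref{agree} says that $\mathbf{B}_\cP^T\mathbf{d}\ge L\mathbf{1}$. Weighting these $M$ inequalities by any feasible $\mathbf{x}$ gives
\begin{align}
\mathbf{1}^T\mathbf{d}\ge\mathbf{x}^T\mathbf{B}_\cP^T\mathbf{d}\ge L\,\mathbf{1}^T\mathbf{x}. \label{convE}
\end{align}

\subsection{Capacity}
In $R$ rounds, a cut $\cK$ carries $R\sum_{e\in\cK}c_e$ bits. Lemmas~\ref{agree} and~\ref{deliver} therefore bound $C_\cP$ by the right-hand side of (\ref{cap}), which we have shown to be achievable. This proves Theorem~\ref{thmB}.

No agreement cut is empty, so (LP1) is feasible. It has a rational optimal solution, and (LP2) is its dual. Substituting optimal solutions into (\ref{achE}) and (\ref{convE}) proves Theorem~\ref{thmE}.

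\section{Some Examples}
\subsection{A wheel with $T=1$}
Let the source be the hub of a wheel whose rim has an even number of nodes, at least four. All links run in both directions. The spokes have capacity $Z\ge4$, and the rim links have capacities $Z$ and $1$ alternately. Any one node may be faulty. The wheel is $3$-connected, so (A1) and (A2) hold.

A record removes at most one node or the links of one pair. If the source is live, every live rim node can still be reached from it by a path of capacity $Z$. So delivery cuts have capacity at least $Z$. An agreement cut with an honest source contains a spoke. With a faulty source, the smallest agreement cut severs the rim at two thin places and has capacity $4$. Hence $C_\cP=4$. Here $\rho^*=2$, and the lower bound in (\ref{old}) is less than $2$ however large $Z$ is.

\subsection{The Petersen graph with $\cP=\{\emptyset\}$}
This graph has $10$ vertices and $15$ edges, and it is $3$-edge-connected. Weight $\frac13$ on one direction of each edge is feasible for (LP1). Weight $\frac12$ on each cut around a single vertex is feasible for (LP2). Both have value $5$, so equality can be tested with $5L+o(L)$ bits and no fewer. The graph is not Hamiltonian, yet it costs no more than a cycle on ten vertices.

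\subsection{Total communication in the complete network}
Suppose that any $T\ge1$ of $N\ge3T+1$ nodes may be faulty, and that we count the total number of bits scheduled on the links. We claim that $(N-1)L+o(L)$ bits suffice for broadcast without error. To first order, this is the cost of simply sending the message to each receiver. It improves the factor $N(N-1)/(N-T)$ of \cite{LV10}.

We choose a new allocation for each record. It is enough to find rational weights on the live links, of total at most $N-1$, that give weight at least $1$ to every cut named in Lemma~\ref{batch}. Scaling by a common denominator $k$ then gives the unit links, and the protocol is otherwise unchanged.

Put $h=N-T$ and $a=1/(h-1)$. Every explaining set leaves at least $h$ nodes that are pairwise joined by live links. In particular, every live node has at least $h-1$ neighbors along live links. Give weight $0$ to links into the source and weight $a$ to its live outgoing links. Every other live node receives total weight $1$, with the part not supplied by the source spread evenly over its other neighbors. The total weight is at most $N-1$. A live link between two nodes other than the source has weight at most $a$, and at least $(1-a)/(N-2)\ge a/2$.

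An agreement cut separates at least $h-1$ pairs, each of weight at least $a$, so it has weight at least $1$. For a delivery cut, let $r=|\cS'|$ and $u=|\cS|$. If $r\le h-1$, its weight is at least $r-r(r-1)a\ge1$. Otherwise $u\le T\le h-2$, and every node of $\cS$ has at least $h-u$ neighbors in $\cS'$. The weight is then at least
\begin{align}
(h-u)\Big(a+\frac{(u-1)a}{2}\Big)=1+\frac{(u-1)(h-2-u)}{2(h-1)}\ge1. \nonumber
\end{align}

\section{Conclusions}
The cut bounds for Byzantine broadcast and for equality testing are tight under every collusion pattern. Both are attained by spreading the symbols of one code over the links, in proportion to the link capacities or to the solution of a linear program. The results are asymptotic: the code is not explicit, and it needs a very large alphabet. It remains open to find efficient codes, and to treat directed networks in which the source can broadcast but some other nodes cannot.

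\appendices
\section{Proof of Theorem~\ref{thmC}}\label{appC}
We use the following theorem of Lov\'asz, Saks and Schrijver \cite{LSS}. \emph{If a graph on $m>k$ vertices stays connected after the deletion of any $k-1$ or fewer vertices, then its vertices can be assigned vectors in $\mathbb{R}^{m-k}$ so that distinct nonadjacent vertices get orthogonal vectors, and any $m-k$ of the vectors are linearly independent.}

The vectors can be taken to be integral. Each vertex has at most $m-k-1$ non-neighbors, so their vectors are independent. Go through the vertices in order, and replace each vector by a nearby rational vector that is orthogonal to the new vectors of its earlier non-neighbors. This is possible because the orthogonal complement of independent vectors depends continuously on them, and rational points are dense in a rational subspace. Small changes preserve linear independence. Finally, clear denominators.

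\subsection{One test graph}
The first lemma is the construction of \cite{VC}, in the form that we need.

\begin{Lem}\label{forms}
Let $H$ be a $k$-edge-connected test graph with vertex set $V$. There are nonzero vectors $a_e\in\Z^k$, one per edge, and integer quadratic forms $f_v$ on $\Z^k$, one per vertex, such that
\begin{itemize}
\item[(i)] $\sum_v f_v(x)=0$ for all $x\in\Z^k$;
\item[(ii)] if vectors $x_v\in\Z^k$ satisfy $a_e\cdot x_u=a_e\cdot x_v$ for every edge $e=uv$, then $\sum_v f_v(x_v)\ge0$, with equality only if all $x_v$ are equal.
\end{itemize}
\end{Lem}
\begin{IEEEproof}
Let $H$ have $m\ge k$ edges. Deleting fewer than $k$ edges leaves $H$ connected, so deleting fewer than $k$ vertices leaves its line graph connected. Hence there are $g_e\in\Z^{m-k}$, any $m-k$ of them independent, with $g_e\cdot g_{e'}=0$ whenever $e$ and $e'$ have no common end. (If $m=k$, take $g_e=0$.)

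For $\lambda\in\mathbb{Q}^m$, let $\Phi(\lambda)=\|\sum_e\lambda_eg_e\|^2$. The zeros of $\Phi$ form a subspace of dimension $k$. Choose $a_e\in\Z^k$ so that $x\mapsto(a_e\cdot x)_e$ is an isomorphism from $\mathbb{Q}^k$ onto this subspace. Any $k$ of the $a_e$ are independent. Indeed, if $a_e\cdot x=0$ for $k$ edges, then the independence of the other $m-k$ vectors $g_e$ forces $a_e\cdot x=0$ for all edges, so $x=0$.

Every nonzero term $(g_e\cdot g_{e'})\lambda_e\lambda_{e'}$ of $\Phi$ involves edges with a common end. Assign it to one such end. This writes $\Phi=\sum_v\Phi_v$, where $\Phi_v$ depends only on the edges at $v$. Define $f_v(x)=\Phi_v((a_e\cdot x)_e)$. Then (i) holds by the choice of the $a_e$.

For (ii), let $\lambda_e$ be the common value of $a_e\cdot x_u$ and $a_e\cdot x_v$. Then $\sum_vf_v(x_v)=\Phi(\lambda)\ge0$. If this is zero, there is an $x\in\mathbb{Q}^k$ with $\lambda_e=a_e\cdot x$ for all $e$. Each vertex $v$ lies on at least $k$ edges, and $a_e\cdot(x_v-x)=0$ on each of them. So $x_v=x$.
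\end{IEEEproof}

Next we apply the method of Behrend \cite{Behrend}.

\begin{Lem}\label{digits}
Let $H$ and $a_e$ be as in Lemma~\ref{forms}, and let $\epsilon>0$. There is an integer $s$ such that, for every sufficiently large integer $b$ and $Q=b^s$, some set $B\subseteq[0:Q-1]^k$ with $|B|\ge Q^{k-\epsilon}$ has the following property. If vectors $z_v\in B$ satisfy $a_e\cdot z_u\equiv a_e\cdot z_v\pmod Q$ for every edge $e=uv$, then all $z_v$ are equal.
\end{Lem}
\begin{IEEEproof}
Let $A=\max_e\|a_e\|_1$ and fix $s>2|V|/\epsilon$. Consider the vectors $z=\sum_{i=0}^{s-1}b^iz^{(i)}$ whose digit vectors $z^{(i)}$ have all entries in $[0:\lfloor(b-1)/A\rfloor]$. There are at least $(b/A)^{ks}$ of them. Define the signature of $z$ to be $\big(\sum_if_v(z^{(i)})\big)_{v\in V}$. It takes $O(b^{2|V|})$ values, where the constant does not depend on $b$. Let $B$ be the largest class with a common signature $(\sigma_v)_{v\in V}$. Then $|B|\ge b^{s(k-\epsilon)}$ for large $b$, and $\sum_v\sigma_v=0$ by (i).

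Let the $z_v\in B$ satisfy the congruences. For an edge $e=uv$, the integers $a_e\cdot(z_u^{(i)}-z_v^{(i)})$ have absolute value less than $b$, and their sum with weights $b^i$ is divisible by $b^s$. Starting from $i=0$, we see that they are all zero. So (ii) applies at each position $i$. Since
\begin{align}
\sum_i\sum_vf_v(z_v^{(i)})=\sum_v\sigma_v=0, \nonumber
\end{align}
equality holds in (ii) at every position. Hence all $z_v$ are equal.
\end{IEEEproof}

\subsection{All test graphs}
Using different bases for different equations, and intersecting translates of the resulting sets, is an idea from work on linear equations \cite{Ruzsa,AFS}. There the coefficients are tailored to particular equations. Here the Chinese remainder theorem supplies them for all graphs together.

A connected test graph has at most $n+1$ vertices. So, up to renaming vertices, there are finitely many $k$-edge-connected test graphs $H_1,\dots,H_I$. Put $\epsilon=\eta/(2I)$. Apply Lemmas~\ref{forms} and~\ref{digits} to each $H_j$, using distinct large primes as the bases. This gives vectors $a_e^{j}$, pairwise coprime moduli $Q_j$, and sets $B_j$. Choose $a_1,\dots,a_n\in\Z^k$ with
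\begin{align}
a_e\equiv a_e^{j}\pmod{Q_j}\quad\text{whenever $e$ is an edge of $H_j$}. \label{crt}
\end{align}
None of these choices depends on $q$.

Let $A_0=\max\{1,\max_e\|a_e\|_1\}$ and $U=\lfloor q/A_0\rfloor$. Let $r_j$ be the least integer with $Q_j^{r_j}\ge U$. Choose independent uniform shifts $\xi_j\in(\Z/Q_j^{r_j}\Z)^k$. Let $X$ be the set of $x\in[0:U-1]^k$ such that, for every $j$, all $r_j$ base-$Q_j$ digit vectors of $(x+\xi_j)\bmod Q_j^{r_j}$ lie in $B_j$.

A given $x$ meets the $j$-th condition with probability $(|B_j|/Q_j^k)^{r_j}\ge(Q_jU)^{-\epsilon}$. Hence some choice of shifts gives
\begin{align}
|X|\ge U^{k-\eta/2}\prod_{j=1}^IQ_j^{-\epsilon}\ge q^{k-\eta} \nonumber
\end{align}
for large $q$. The codeword of $x\in X$ is $(a_1\cdot x,\dots,a_n\cdot x)$. Each coordinate takes at most $A_0U\le q$ values, which we rename as elements of $[1:q]$.

Suppose that vectors $x_v\in X$, placed on the vertices of $H_j$, satisfy $a_e\cdot x_u=a_e\cdot x_v$ on every edge $e=uv$. Put $z_v=(x_v+\xi_j)\bmod Q_j^{r_j}$. Then $a_e\cdot(z_u-z_v)\equiv0\pmod{Q_j^{r_j}}$ on every edge.

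Assume that the $z_v$ are not all equal. Let $i<r_j$ be the lowest position at which their base-$Q_j$ digit vectors are not all equal, and call these digit vectors $\delta_v\in B_j$. For all $u,v$,
\begin{align}
z_u-z_v\equiv Q_j^{i}(\delta_u-\delta_v)\pmod{Q_j^{i+1}}. \nonumber
\end{align}
So $a_e\cdot(\delta_u-\delta_v)\equiv0\pmod{Q_j}$ on every edge. By (\ref{crt}), the same holds with $a_e^j$ in place of $a_e$. Lemma~\ref{digits} now says that the $\delta_v$ are all equal, a contradiction.

Thus the $z_v$ are equal, and since $Q_j^{r_j}\ge U$, so are the $x_v$. Applying this to two vertices joined by $k$ parallel edges shows that distinct elements of $X$ have distinct codewords. Hence the code has size $|X|$, and Theorem~\ref{thmC} is proved.

\section{Proof of Corollary~\ref{corH}}
Let $k=\lceil n/(t-1)\rceil$, so that $n>(k-1)(t-1)$. The bound $p_t(n,q)=O(q^k)$ is in \cite{BESZ}. It remains to show that the code of Theorem~\ref{thmC} is a $t$-perfect hash family.

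Suppose that there are $t$ distinct codewords such that, in each coordinate $e$, some two of them agree. Join two such codewords by an edge $e$. This gives a test graph with $t$ vertices and $n$ edges.

Take a minimal nonempty vertex set $Y$ that spans more than $(k-1)(|Y|-1)$ edges. It exists because the whole vertex set qualifies, and $|Y|\ge2$. If $Y$ is split into two nonempty parts, then by minimality the parts together span at most $(k-1)(|Y|-2)$ edges. So at least $k$ edges cross the split, and $Y$ induces a $k$-edge-connected test graph. By Theorem~\ref{thmC}, the codewords in $Y$ are equal, a contradiction.

\end{document}
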